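\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\llbracket #1\rrbracket}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Mixing and LDP for singular wave equations]{Exponential Mixing and Full Large Deviations for the Renormalized Cubic Wave Equation with Localized Heat Baths}
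\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the renormalized cubic wave equation on the two-dimensional torus, with localized damping and localized space-time white noise. The temperature may vary in space, so no Gibbs measure is available. We prove pathwise bounds that are uniform in time, construct an exponentially mixing steady state, and obtain the full large deviation principle (LDP) for empirical distributions. The energy estimate for this equation loses a logarithm that damping cannot absorb. We avoid the loss by averaging over all noises that produce nearly the same solution. The average solves a classical wave equation, whose force is controlled by a metric entropy bound.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A damped wave under random forcing is expected to settle into a statistical steady state. The \emph{large deviation principle} (LDP) measures how unlikely it is that its empirical distribution $L_t$ stays away from that state:
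\[\PP(L_t\approx\sigma)\approx e^{-t\cI(\sigma)}\quad\text{as }t\to\infty.\]
For the cubic wave equation with localized damping, mixing was proved in \cite{LWXZZ}, and an LDP with a local lower bound in \cite{CLXZ}. The noise in these works is bounded and regular. The noise that accompanies a friction $a(x)$ in a heat bath is white in space and time, and in dimension two it makes the equation singular.

We have two aims:
\begin{enumerate}
\item To prove mixing and the full LDP for such heat baths, at arbitrary and possibly different temperatures, without ultraviolet cutoff.
\item To find a method for long-time bounds on singular wave equations that does not rely on an invariant measure.
\end{enumerate}

\subsection{Main result}
On $\T=(\R/2\pi\mathbb Z)^2$ we study
\begin{equation}\label{eq}
\cL u+\wick{u^3}=\chi(x)\xi,\qquad \cL:=\partial_t^2+a(x)\partial_t+1-\Delta,
\end{equation}
where $\xi$ is white noise on $\R\times\T$. The coefficients satisfy the following.
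\begin{enumerate}
\item[$\mathbf{(S1)}$] (\textbf{Localized damping}) \emph{The function $a\in C^\infty(\T)$ is non-negative, and is positive on $\Gamma:=\{x_1=0\}\cup\{x_2=0\}$.}
\item[$\mathbf{(S2)}$] (\textbf{Localized noise}) \emph{The function $\chi\in C^\infty(\T)$ is non-zero wherever $a>0$.}
\end{enumerate}
Both may be supported in an arbitrarily thin neighbourhood of $\Gamma$. Heat baths with a temperature profile $\Theta(x)>0$ correspond to $\chi^2=2a\Theta$.

Write $u[t]=(u,\partial_tu)(t)$ and $\cH^\sigma=H^\sigma\times H^{\sigma-1}$. We fix any $\sigma_0>0$ and set
\[s:=1-10^{-4},\qquad \cH:=\cH^s,\qquad \cH':=\cH^{3/4},\qquad \cX:=\cH^{-\sigma_0}.\]
Let $Z$ be the stationary solution of $\cL Z=\chi\xi$, and let $\bZ=(Z_1,Z_2,Z_3)$ collect its Wick powers $Z_j=\wick{Z^j}$ (Lemma~\ref{wick}). As in \cite{GKO}, a solution of \eqref{eq} is $u=Z+v$, where
\begin{equation}\label{veq}
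\cL v+\cN(v;\bZ)=0,\quad v[0]=v_0,\qquad \cN(v;\bZ):=v^3+3Z_1v^2+3Z_2v+Z_3 .
\end{equation}
The counterterm is a function of $x$; its leading term is computed in Lemma~\ref{variance}.

\begin{definition}
An \emph{admissible datum} is an $\cH$-valued random variable $v_0$ such that $\mathcal F_0:=\sigma(v_0,\xi|_{t<0})$ is independent of $\xi|_{t>0}$. The corresponding $u$ is an \emph{admissible solution}, and its empirical distribution is $L_t:=\frac1t\int_0^t\delta_{u[t']}\,dt'\in\mathcal P(\cX)$.
\end{definition}

In particular, every deterministic element of the energy space $\cH^1$ is an admissible datum.

\begin{maintheorem}
Assume $\mathbf{(S1)}$ and $\mathbf{(S2)}$. There are $C,\gamma>0$ such that the following hold.
\begin{enumerate}
\item[(a)] \textbf{Dissipativity.} There is a process $\rho$, with $\sup_t\E\rho(t)^q<\infty$ for all $q$, such that almost surely, for all $v_0\in\cH$ simultaneously, the solution of \eqref{veq} is global and
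\[\|v[t]\|_{\cH}\le\rho(t)+Ce^{-\gamma t}\|v_0\|_\cH^5,\qquad t\ge0.\]
\item[(b)] \textbf{Exponential mixing.} There is a stationary admissible solution. Its one-time law $\mu_*\in\mathcal P(\cX)$ is unique. For every admissible solution and every bounded Lipschitz $f\colon\cX\to\R$,
\begin{equation}\label{mix}
\E\big|\E\big(f(u[t])\,|\,\mathcal F_0\big)-\langle f,\mu_*\rangle\big|\le C\|f\|_L\,\E\min\{1,(1+\|v_0\|_\cH)e^{-\gamma t}\}.
\end{equation}
\item[(c)] \textbf{Full LDP.} There is a convex good rate function $\cI\colon\mathcal P(\cX)\to[0,\infty]$, vanishing exactly at $\mu_*$, such that for closed $F$ and open $G$,
\[\limsup_{t\to\infty}\frac1t\log\PP(L_t\in F)\le-\inf_F\cI,\qquad \liminf_{t\to\infty}\frac1t\log\PP(L_t\in G)\ge-\inf_G\cI .\]
For each $R_0$, these bounds are uniform over admissible data with $\|v_0\|_\cH\le R_0$. The function $\cI$ is the Legendre transform of the pressure $\Lambda(V)=\lim_t\frac1t\log\E e^{t\langle V,L_t\rangle}$, $V\in C_b(\cX)$, and does not depend on the datum.
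\end{enumerate}
\end{maintheorem}

\begin{remark}
By the contraction principle, the time averages of every $f\in C_b(\cX)$ satisfy the LDP on the whole real line. Uniqueness in (b) is asserted among admissible solutions, as the equation has no meaning for a general element of $\cX$; compare \cite{Tol}. Our proof uses that the noise is unbounded, so it does not apply to the model of \cite{CLXZ}.
\end{remark}

\subsection{Strategy and ingredients}
The energy identity for \eqref{veq} contains the term $\int \partial_tv\,v^2Z$. It is as large as the energy, and larger by a logarithm because $Z$ is unbounded. This leads to the double exponential bound of \cite{GKOT}. We replace that estimate by the first of the following three properties.

\begin{itemize}
\item \textbf{Pathwise dissipativity.} Suppose that on some event a large solution fails to decay. We cut the event into cells on which this solution is known up to an error $r$ in $L^\infty$. At energy $E$, about $\exp(E/r)$ cells suffice, so the mean of the noise over a typical cell has squared $L^2$ norm about $E/r$. The mean of $u$ over the cell therefore solves the \emph{classical} damped equation with a small force, and its energy decays. Sixteen repetitions give a contradiction.
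\item \textbf{Irreducibility.} We switch off the low modes of the noise and amplify a band of high modes to cancel the $x$-dependent counterterm. The equation becomes nearly deterministic, and can then be steered between any two states.
\item \textbf{Coupling condition.} An observability inequality for distributional potentials gives a finite-dimensional feedback that contracts nearby solutions.
\end{itemize}
Gaussian isoperimetry converts these properties into mixing and the LDP. It takes the place of a Lyapunov function.

Several ingredients adapt known ideas. Decomposing an event into cells of low complexity is the theme of nonlinear large deviations \cite{CD,Eld}. Our entropy count is a version of the perceptron mistake bound \cite{Nov}. Fast oscillations are used to offset a renormalization in the support theorems of \cite{CF,TW}. Controllability by stabilization and time reversal follows \cite{DLZ}. The passage from control to coupling follows \cite{Shi,LWXZZ}, with a regularized inverse as in \cite{HM,KNS}. The LDP is obtained by the Ruelle--Lanford method.

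We close with the earlier results. For regular noise, the LDP for dissipative PDEs with bounded kicks was proved in \cite{JNPS}. Local LDPs for waves are in \cite{MN,CLXZ}, and a full LDP for locally damped dispersive equations, with data in the support of the invariant measure, is in \cite{CX}. A spectral gap for the three-dimensional cubic wave equation with degenerate noise is in \cite{LL}, and unique ergodicity in two dimensions for non-singular noise is in \cite{FT}.

For the singular equation, the ergodic results known to us concern constant damping in equilibrium: invariance of the Gibbs measure \cite{GKOT}, its ergodicity \cite{Tol}, and $L^2$ convergence rates \cite{BDL}. The lack of good long-time estimates for an individual solution is singled out as an obstacle in \cite[Section 1.1]{Tol}. Out of equilibrium, steady states were constructed for finite chains in \cite{EPR}. For a related one-dimensional wave model there are global solutions \cite{RBT}, steady states with an ultraviolet cutoff \cite{WT}, and a perturbation theory \cite{GT}. We know of no earlier construction of a non-equilibrium steady state for a renormalized wave equation.

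Section~\ref{sec2} states the three properties and verifies them. Section~\ref{sec3} derives mixing and the LDP. The Appendix contains Gaussian estimates and estimates for deterministic waves.

\medskip
\noindent\textbf{Notation.} We write $\Box=\partial_t^2-\Delta$, and $W^{\sigma,p}$ for Bessel potential spaces. The closed ball of radius $R$ in $\cH$ is $B_\cH(R)$; it is compact in $\cH'$. We put $\|f\|_L=\|f\|_\infty+\operatorname{Lip}(f)$. The space $\mathcal P(\cX)$ carries the dual-Lipschitz distance, with open balls $B(\sigma,\eps)$. The energy is
\[\cE(m)=\int_{\T}\tfrac12\big(|\partial_tm|^2+|\nabla m|^2+m^2\big)+\tfrac14m^4 .\]

\section{Model and results}\label{sec2}

\subsection{The random dynamical system}
Let $S(t)$ be the group associated with $\cL$. Every line meets $\Gamma$ within a bounded length, so
\begin{equation}\label{decay}
\|S(t)\|_{\cH^\sigma\to\cH^\sigma}\le Ce^{-ct},\qquad t\ge0,\quad 0\le\sigma\le2 .
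\end{equation}
For $\sigma=1$ this is \cite{RT}. The cases $\sigma=0,2$ follow by conjugating with the generator, and the others by interpolation. For $h\in\fh:=L^2(\R\times\T)$ define $Kh$ by $(Kh)[t]=\int_{-\infty}^tS(t-t')(0,\chi h(t'))\,dt'$. Thus $Z=K\xi$.

We use the fractional Leibniz rule and its dual form
\[\|fg\|_{W^{-\eps,r}}\lesssim\|f\|_{W^{-\eps,p}}\|g\|_{W^{\eps,q}},\qquad \tfrac1r=\tfrac1p+\tfrac1q,\quad 1<p,q,r<\infty .\]
Let $\mathcal Z=W^{-1/12,6}\times W^{-1/12,3}\times H^{-1/12}$. Since $H^{3/4}\subset W^{1/12,6}$, the formula
\[\bZ\oplus k:=\big(Z_1+k,\ Z_2+2Z_1k+k^2,\ \cN(k;\bZ)\big)\]
defines a continuous polynomial action of $H^{3/4}$ on $\mathcal Z$. Hence the equation
\begin{equation}\label{forced}
\cL v+\cN(v;\bZ)=f,\qquad v[t_0]=v_0,
\end{equation}
is locally well posed in $\cH'$. Its solution depends smoothly on $v_0$, on $\bZ\in C_t\mathcal Z$, and on the linear response to $f$ in $C_t\cH'$. Existence on a given compact interval is an open condition. For small $\eps>0$,
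\begin{equation}\label{cubic}
\|\cN(v;\bZ)\|_{H^{-\eps}}\lesssim(1+\|\bZ\|_{W^{-\eps,\infty}})(1+\|v\|_{H^{3/4}})^3,
\end{equation}
so the solution stays in $\cH$ if $v_0\in\cH$ and $f\in L^2_{\rm loc}H^{s-1}$.

Fix an integer $T_0$ so large that Lemma~\ref{obs} holds and $\|S(T_0)\|_{\cH'\to\cH'}\le1/8$. We call $I_j=[jT_0,(j+1)T_0]$ the $j$-th \emph{block}. In the trigonometric product basis of $L^2(I_j\times\T)$, the noise is a sequence $\omega_j=(\omega_{j,i})_{i\ge1}$ of independent standard Gaussians. We identify $\xi$ with $\omega=(\omega_j)_{j\in\mathbb Z}$, write $\omega_-$ for the past $(\omega_j)_{j<0}$, and put $|\omega_j|_*^2=\sum_ii^{-2}\omega_{j,i}^2$.

We define $Z(\omega)$ by its series in these coordinates, and $\bZ(\omega)$ as the limit along dyadic mollifications. The set where these limits exist has full measure and is invariant under translation by $\fh$. On it,
\begin{equation}\label{cov}
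\bZ(\omega+h)=\bZ(\omega)\oplus Kh,\qquad h\in\fh .
\end{equation}
For a solution $u$ put $\wick{u^2}=Z_2+2Zv+v^2$ and
\[X_j:=1+|\omega_j|_*+\sup_{I_j}\big(\|u\|_{W^{-1/12,6}}+\|\wick{u^2}\|_{W^{-1/12,3}}\big).\]
The index $j$ is \emph{$M$-regular} if $X_j^{0.9}+\dots+X_{j+i-1}^{0.9}\le Mi$ for all $i\ge1$. If $u'$ is a second solution, whose noise $\omega'$ differs from $\omega$ by an $L^2$ function before time $jT_0$, we put $d_j=\|u[jT_0]-u'[jT_0]\|_{\cH'}$.

Here are the three properties.
\begin{itemize}
\item[$\mathbf{(D)}$] \textbf{Pathwise dissipativity.} There is a process $\rho$, stationary under integer shifts and with $\sup_{[0,1]}\rho$ in every $L^q(\PP)$, such that almost surely, for all $t_0$, $v_0\in\cH$ and $f\in L^2_{\rm loc}H^{s-1}$, the solution of \eqref{forced} exists for all $t\ge t_0$ and
\begin{equation}\label{D}
\|v[t]\|_\cH\le\rho(t)+C\Big(e^{-c(t-t_0)}\|v_0\|_\cH^8+\int_{t_0}^te^{-c(t-t')}\|f(t')\|_{H^{s-1}}^2dt'\Big)^{0.53}.
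\end{equation}
\item[$\mathbf{(I)}$] \textbf{Irreducibility.} For $R,\eps>0$ there is $T\in T_0\mathbb N$ such that the following holds with probability at least $1-\eps$. For all $v_0,v_1\in B_\cH(R)$ and $\delta>0$ there is $h\in L^2((0,T)\times\T)$ for which the solution of \eqref{forced} with $t_0=0$ and $f=\chi h$ satisfies $\|v[T]-v_1\|_{\cH'}<\delta$.
\item[$\mathbf{(C)}$] \textbf{Coupling condition.} For $M\ge1$ there are $\delta,C_*>0$ and a randomized rule, the \emph{local step}. From $\omega_j$ and the histories of $u,u'$ it produces $\omega_j'$, and declares the step accepted or rejected. Given the histories, $\omega'_j$ is a white noise, and always $\|\omega_j'-\omega_j\|_{L^2}\le C_*$. Suppose that $j$ is $M$-regular for $u$, that $d_j\le\delta$, and that the rule is used from block $j$ on. Then, conditionally on all of $\omega$ and on the histories, the first rejection occurs in block $j+i$ with probability at most $e^{-i/2}/10$. Before the first rejection,
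\[d_{j+i}\le\delta e^{-i/2},\qquad \sup_{I_{j+i}}\|u[t]-u'[t]\|_{\cH'}\le C_*e^{-i/3}.\]
\end{itemize}

\begin{theorem}\label{abstract}
Properties $\mathbf{(D)}$, $\mathbf{(I)}$ and $\mathbf{(C)}$ imply statements {\rm(b)} and {\rm(c)} of the Main Theorem.
\end{theorem}

The proof occupies Section~\ref{sec3}.

\subsection{Proof of the Main Theorem}
Statement (a) is \eqref{D} with $f=0$, after adding a constant to $\rho$. By Theorem~\ref{abstract}, it remains to verify the three properties.

\subsubsection{Verification of pathwise dissipativity}
We will need \eqref{D} for a wider class of triples.

\begin{definition}
A \emph{Gaussian driver} is a random triple $\bZ$, continuous in time with values in $W^{-\eps,\infty}$ for every $\eps>0$, such that:
\begin{enumerate}
\item[(i)] $\sup_t\E\sup_{[t,t+1]}\|\bZ\|^q_{W^{-\eps,\infty}}<\infty$ for all $\eps,q$;
\item[(ii)] $Z_1=K'\xi$ for a linear map $K'$ on $\fh$ satisfying
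\begin{equation}\label{CM}
\sup_t\Big(\|(K'h)[t]\|_{\cH^1}+\|\Box K'h\|_{L^2((t,t+1)\times\T)}\Big)\le A_0\|h\|_\fh .
\end{equation}
\end{enumerate}
\end{definition}

The triple in \eqref{veq} is a Gaussian driver by \eqref{decay} and Lemma~\ref{wick}. The class is invariant under time reversal.

\begin{proposition}\label{propD}
For every Gaussian driver, almost surely all solutions of \eqref{forced} are global and satisfy \eqref{D}. The quantities $\sup_t\E\sup_{[t,t+1]}\rho^q$ are bounded in terms of the constants in {\rm(i)} and {\rm(ii)}. For the driver in \eqref{veq}, $\rho$ is stationary under integer shifts.
\end{proposition}

The first tool is an entropy bound. Call a function \emph{$N$-limited} if its spatial Fourier support lies in $\{|n|\le N\}$. For an interval $J$, let $\mathcal M(J,N,E)$ be the set of $N$-limited $m$ with
\[\sup_J\cE(m)\le E,\qquad \|\cL m+m^3\|^2_{L^2(J\times\T)}\le E .\]

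\begin{lemma}\label{entropy}
Let $N$ be large, $1\le|J|\le N$ and $1\le r\le E\le N$. Then $\mathcal M(J,N,E)$ is covered by $\exp(C|J|^2Er^{-1}\log^2N)$ balls of radius $4r$ in $L^\infty(J\times\T)$.
\end{lemma}

\begin{proof}
Work in the Hilbert space of $N$-limited pairs $\mathbf e=(e,e')$ with the $\cH^1$ norm. Let $\mathcal A$ consist of the functionals
\[\pm e(x),\qquad \pm(1-\Delta)^{-1}e'(x),\qquad \pm\partial_{x_i}(1-\Delta)^{-1}e'(x),\]
with $x$ in a grid of mesh $c/N$. We identify them with vectors. Then $|\mathcal A|\lesssim N^2$, and each has squared norm at most $\Lambda_N:=C\log N$. Put $|\mathbf e|_{\mathcal A}=\max_{\alpha\in\mathcal A}\alpha(\mathbf e)$. By Bernstein's inequality, the supremum of an $N$-limited function is at most twice its maximum modulus on the grid. Hence $\|e\|_\infty\le2|\mathbf e|_{\mathcal A}$, and for $m\in\mathcal M$,
\begin{equation}\label{W11}
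|\langle e',m^3\rangle|\lesssim|\mathbf e|_{\mathcal A}\|m^3\|_{W^{1,1}}\lesssim|\mathbf e|_{\mathcal A}\|m\|_{L^4}^2\|m\|_{H^1}\lesssim|\mathbf e|_{\mathcal A}E .
\end{equation}

We construct a predictor $\mathbf p(t)$ for $m[t]$, with error $\mathbf e=m[t]-\mathbf p$. It starts from zero, and follows the unitary group of $\partial_t^2+1-\Delta$ between the points of a time grid of mesh $N^{-4}$. At each grid time, including the initial one, we add $(r/\Lambda_N)\alpha$ to $\mathbf p$ as long as some $\alpha\in\mathcal A$ has $\alpha(\mathbf e)>r$. Each such correction lowers $\|\mathbf e\|^2$ by at least $r^2/\Lambda_N$. Between grid times,
\[\tfrac{d}{dt}\|\mathbf e\|^2=2\langle e',g-m^3\rangle,\qquad g:=\cL m+m^3-a\partial_tm,\qquad \|g\|_{L^1L^2}\lesssim|J|\sqrt E .\]
Since $\|m^3\|_{L^2}\lesssim E$, we have the crude bound $\|\mathbf e\|\lesssim|J|E\le N^2$. So $|\mathbf e|_{\mathcal A}$ changes by less than $1$ during a time step, and $|\mathbf e|_{\mathcal A}\le2r$ throughout.

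Let $D=\sup\|\mathbf e\|^2$ and let $n$ be the number of corrections. By \eqref{W11},
\[D+nr^2/\Lambda_N\lesssim E+|J|\sqrt{ED}+|J|rE .\]
Thus $n\lesssim|J|^2Er^{-1}\log N$. The predictor is determined by its list of corrections, and there are $O(N^7)$ choices for each entry. Its first component is within $4r$ of $m$.
\end{proof}

The next lemma is the central step. Put $\sz{v(t)}:=\|v[t]\|_\cH+\|v(t)\|_{L^4}^2$.

\begin{lemma}\label{key}
There is $A>0$, depending only on $a$, with the following property. Let $\bZ$ be a Gaussian driver, $\tau\in\R$, $R$ large, $J=[\tau-17A\log R,\tau]$ and $\eps=10^{-8}$. Outside an event of probability $O(R^{-q})$ for every $q$, we have $\|\bZ\|_{W^{-\eps,\infty}}\le R^\eps$ on $J\cup[\tau,\tau+1]$, and every $v$ with $v[\cdot]\in C(J;\cH)$ and
\begin{equation}\label{hyp}
\sup_J\sz v<2R,\qquad \|\cL v+\cN(v;\bZ)\|_{L^2(J;H^{s-1})}<2R^{0.96}
\end{equation}
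satisfies $\sz{v(\tau)}\le R^{0.995}$.
\end{lemma}

\begin{proof}
The bound on $\bZ$ fails with probability $O(R^{-q})$ by (i). Let $B$ be the event that it holds, and that some $v$ satisfies \eqref{hyp} and $\sz{v(\tau)}>R^{0.995}$. These conditions are open in the separable Banach space $\{v:v[\cdot]\in C(J;\cH),\ \cL v\in L^2H^{s-1}\}$. So $B$ is measurable, and on $B$ we can choose such a $v=v(\omega)$ measurably, with countably many values. We assume $\PP(B)>e^{-R}$ and derive a contradiction. Set
\[f=\cL v+\cN(v;\bZ),\qquad N=R^{100},\qquad r=N^{1-s}=R^{0.01}.\]

\medskip\noindent\emph{Step 1: Frequency truncation.}
Let $P$ be a smooth Fourier cutoff to $|n|\le N$, equal to one for $|n|\le N/2$. Put $V=Pv$ and $Y=PZ_1$. On $B$ we have $\|Y\|_\infty\le r$, $\|V[t]\|_{\cH^1}\lesssim rR$ and $\|V\|_{L^4}^2\lesssim R$. We claim that
\begin{equation}\label{trunc}
\cL V+(V+Y)^3=g,\qquad \|g\|_{L^2(J\times\T)}\lesssim Rr^{-3}.
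\end{equation}
Indeed,
\[g=Pf+[a,P]\partial_tv+\big(V^3-P(v^3)\big)+3\big(V^2Y-P(v^2Z_1)\big)+\big(3VY^2+Y^3-P(3Z_2v+Z_3)\big).\]
The first term has norm $O(rR^{0.96})=O(Rr^{-3})$. We estimate the others in $L^2(\T)$ at fixed time. The second is $O(N^{-s}R)$. The third is $O(N^{-1/4}R^3)$, because $\|V-v\|_{L^6}\lesssim N^{-1/4}R$ and $\|v^3\|_{H^{1/4}}\lesssim R^3$.

In the fourth term we may replace $V^2$ by $v^2$ at a cost $O(rN^{-1/4}R^2)$. Split $v^2=\phi_{\rm lo}+\phi_{\rm hi}$ at frequency $\sqrt N$, and note that $\|v^2\|_{H^{1/2}}\lesssim R^2$. Since $\|Z_1\phi\|_{H^{-\eps}}\lesssim R^\eps\|\phi\|_{H^{2\eps}}$, the part $\phi_{\rm hi}$ contributes $O(N^{2\eps-1/4}R^{2+\eps})$. In $[\phi_{\rm lo},P]Z_1$ only frequencies $O(N)$ of $Z_1$ occur, and the kernel of $P$ gives the bound $CN^{-1}\|\nabla\phi_{\rm lo}\|_{L^2}N^\eps R^\eps$. So the fourth term is $O(1)$.

Finally, interpolation between $L^2$ and $H^{1/2}$ gives
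\begin{equation}\label{interp}
\|v\|_{H^{2\eps}}\lesssim R^{1/2+2\eps},\qquad \|v^2\|_{H^{2\eps}}\lesssim R^{1+4\eps}.
\end{equation}
Hence the fifth term is $O(R^{0.52})$. This proves \eqref{trunc}.

\medskip\noindent\emph{Step 2: Conditioning.}
For $0\le j\le16$ let $J_j=[\tau-(17-j)A\log R,\tau]$ and $E_j=R^2r^{3-j/2}$. We construct events $B_j\subset B$ with $\PP(B_j)\ge2^{-j}e^{-R}$, and countably valued random functions $m_j$ on $B_j$, such that
\begin{equation}\label{ind}
m_j\in\mathcal M(J_j,N,E_j),\qquad \|V-m_j\|_{L^\infty(J_j\times\T)}\le C_jr .
\end{equation}
Take $B_0=B$ and $m_0=V$. Then $\cE(V)\lesssim r^2R^2$ and, by \eqref{trunc}, $\|\cL V+V^3\|^2_{L^2}\lesssim r^2R^2\log R$. So \eqref{ind} holds for $j=0$.

Assume \eqref{ind} for some $j<16$. Lemma~\ref{entropy} partitions $B_j$ into $n_j\le\exp(CE_jr^{-1}\log^4R)$ cells, on each of which $V$ varies by $O(r)$ in $L^\infty(J_j\times\T)$. Let $B_{j+1}$ be the union of the cells of probability at least $\PP(B_j)/(2n_j)$. On such a cell $\mathcal C$ define
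\[m_{j+1}=m:=\E(V+Y\,|\,\mathcal C),\qquad w:=V+Y-m .\]
Then $|w|\lesssim r$ on $\mathcal C$, and so $|V-m|\lesssim r$.

By \eqref{bary}, $\E(Y|\mathcal C)=PK'h$ for some $h\in\fh$ with $\|h\|^2_\fh\le2\log(1/\PP(\mathcal C))\lesssim E_jr^{-1}\log^4R$. Average \eqref{trunc} over $\mathcal C$. The term $3m^2w$ has mean zero, so
\[\cL m+m^3=\cL PK'h+\E(g|\mathcal C)-3m\,\E(w^2|\mathcal C)-\E(w^3|\mathcal C).\]
Using \eqref{CM}, \eqref{trunc} and $\|m(t)\|^2_{L^2}\lesssim R$, we get
\[\|\cL m+m^3\|^2_{L^2(J_j\times\T)}\lesssim E_jr^{-1}\log^5R+R^2r^{-6}+r^4R\log R=o(E_{j+1}).\]
Moreover $\|m[t]\|_{\cH^1}\le R^2$, so $\cE(m)\lesssim R^8$. If $A$ is large, Lemma~\ref{mult} gives $\cE(m)\le E_{j+1}$ on $J_{j+1}$. This completes the induction.

\medskip\noindent\emph{Step 3: Recovery of $v$.}
Take a point of $B_{16}$, and write $m=m_{16}$ and $E=E_{16}=R^2r^{-5}$. On $J_{16}$ we have $|(V+Y)^3-m^3|\lesssim rm^2+r^3$, which is $O(r\sqrt E)$ in $L^2(\T)$. Subtracting the equations for $V$ and $m$, and using \eqref{decay} with $A$ large, we obtain
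\[\|V[\tau]\|_{\cH^1}\lesssim r\sqrt E=Rr^{-3/2}.\]
Also $\|v(\tau)\|_{L^4}^2\lesssim\sqrt E+r^2$, by \eqref{ind} and the bound on $V-v$ in Step 1.

For the high frequencies use Duhamel's formula for $v$ on $J$. The response to $v^3$ is $O(R^3)$ in $\cH^{5/4}$. By \eqref{interp}, the response to $\cN(v;\bZ)-v^3$ is $O(R^{1+5\eps})$ in $\cH^{1-\eps}$. Hence
\[\|(1-P)v[\tau]\|_\cH\lesssim1+R^{0.96}+N^{s-5/4}R^3+N^{s-1+\eps}R^{1+5\eps}\lesssim Rr^{-0.9}.\]
Thus $\sz{v(\tau)}\lesssim R^{0.991}$, which contradicts the choice of $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propD}]
Let $R_j=\exp(0.996^{-j})$, so that $R_j^{0.996}=R_{j-1}$. Say that the scale $R=R_j$ \emph{fails at $t$} if the exceptional event of Lemma~\ref{key} occurs for some $\tau\in[t-R,t]\cap\lceil R^{10}\rceil^{-1}\mathbb Z$. Let $\rho_0(t)$ be a large constant plus the largest failing scale. A union bound controls all moments of $\sup_{[t,t+1]}\rho_0$.

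Let $R=R_j>\rho_0(t)$ and $t'\in[t-R/2,t]$. Then
\begin{equation}\label{step}
\sz v\le R\ \text{ and }\ \|f\|_{L^2H^{s-1}}\le R^{0.96}\ \text{ on }[t'-17A\log R-1,t']\quad\Longrightarrow\quad\sz{v(t')}\le R^{0.996}.
\end{equation}
To see this, apply Lemma~\ref{key} at the last grid point $\tau\le t'$. Pass from $\tau$ to $t'$ using Duhamel's formula with \eqref{cubic}, and the bound $\|v(t')-v(\tau)\|_{L^4}\lesssim R|t'-\tau|^{s-1/2}$.

Suppose first that $v$ solves $\cL v+\cN(v;\bZ)=f$ on $(-\infty,t]$ and is bounded in $\cH$. Put $\Phi^2=\int_{-\infty}^te^{-c(t-t')}\|f(t')\|^2_{H^{s-1}}dt'$. Let $j$ be minimal with $R_j>\max\{\rho_0(t),\Phi^{1/0.95}\}$. We claim that $\sz{v(t)}\le R_{j-1}$.

If not, \eqref{step} yields times $t=\tau_0\ge\tau_1\ge\cdots$ with
\[\sz{v(\tau_i)}>R_{j+i-1},\qquad \tau_i-\tau_{i+1}\le17A\log R_{j+i}+1 .\]
Indeed, $\log R_j$ grows geometrically, so the $i$-th window lies within $A'\log R_{j+i}$ of $t$, with $A'$ depending only on $A$. If $c\le1/(50A')$, the norm of $f$ on this window is at most $\Phi R_{j+i}^{0.01}\le R_{j+i}^{0.96}$, so \eqref{step} applies. The sequence contradicts the boundedness of $v$. Therefore $\sz{v(t)}\le\rho_0(t)+\Phi^{1.06}$.

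A solution starting at $t_0$ is extended to the past by the linear solution with the same datum, cut off smoothly in $[t_0-1,t_0]$. By \eqref{cubic}, the force needed for $t'<t_0$ satisfies
\[\|f(t')\|_{H^{s-1}}^2\lesssim(1+\|\bZ(t')\|_{W^{-\eps,\infty}})^8+\mathbf 1_{t'>t_0-1}\|v_0\|_\cH^8 .\]
This gives \eqref{D} on the interval of existence, with
\[\rho(t)=\rho_0(t)+C\int_{-\infty}^te^{-c(t-t')}(1+\|\bZ(t')\|_{W^{-\eps,\infty}})^8dt' .\]
Since $\rho$ is locally bounded, the solution is global. The construction commutes with integer time shifts.
\end{proof}

\subsubsection{Verification of irreducibility}
We begin with a deterministic fact.

\begin{lemma}\label{stab}
Let $0\le D\in C^1(\T)$. The solutions of $\cL v+3Dv+v^3=0$ tend to zero in $\cH'$, uniformly for data in bounded subsets of $\cH$.
\end{lemma}

\begin{proof}
By Proposition~\ref{propD} for the driver $(0,D,0)$, these solutions remain bounded in $\cH$. By \eqref{decay}, each is the sum of an exponentially decaying term and a term bounded in $\cH^{5/4}$. If the lemma fails, time translation and the Arzel\`a--Ascoli theorem give a solution on $(-\infty,0]$, bounded in $\cH^{5/4}$, with $v[0]\ne0$.

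The quantity $\cE(v)+\frac32\int Dv^2$ is bounded and has derivative $-\int a|\partial_tv|^2$. So $\int_{-\infty}^0\int a|\partial_tv|^2<\infty$. The function $\phi=\partial_tv$ solves $\cL\phi+3(D+v^2)\phi=0$ and is bounded in $\cH^{1/4}$. Interpolation and Lemma~\ref{obs} with $\sigma=1/8$ give $\phi[t]\to0$ in $\cH^{1/8}$ as $t\to-\infty$.

Hence $(1-\Delta+3D)v+v^3\to0$ in $H^{-1}$, and pairing with $v$ gives $v\to0$ in $H^1$. The energy is non-increasing and tends to zero at $-\infty$. Thus $v\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of $\mathbf{(I)}$]
\emph{Step 1: Silencing the noise.}
Take $\sigma_N,\theta,\theta_0$ from Lemma~\ref{variance}, and fix $b\ge1$ such that $D:=\theta(0,\cdot)\log b-\theta_0(0,\cdot)\ge0$. Let $\mathcal B_N$ be the following operator on $\fh$. At times $|t|\le N$ it multiplies the Fourier modes $|n|\le N$ by $0$, and the modes $N<|n|\le bN^2$ by $\sqrt2$. Everything else is unchanged. Put
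\[Z^N=K\mathcal B_N\xi,\qquad k_N=Z^N-Z,\qquad \bZ^N=\bZ\oplus k_N .\]
The function $k_N$ is driven by finitely many Brownian motions. So $k_N[\cdot]$ is continuous in $\cH^1$, vanishes for $t\le-N$, and decays exponentially for $t\ge N$.

Compute the Wick powers with a cutoff on the modes of $\xi$, as Lemma~\ref{wick} permits. The variances of the truncations of $Z^N$ and $Z$ differ by
\[\kappa_N(t)=D_N\big((t-N)_+\big)-D_N\big((t+N)_+\big),\qquad D_N:=\sigma_{bN^2}-2\sigma_N .\]
With Wick powers of $Z^N$ taken relative to its own law, it follows that
\[\bZ^N=\big(Z^N,\ \wick{(Z^N)^2}+\kappa_N,\ \wick{(Z^N)^3}+3\kappa_NZ^N\big).\]
The terms in $\log N$ cancel in $D_N$. So $\kappa_N(t)$ is bounded in $C^1$, uniformly in $N$ and $t$, and tends to $D$ locally uniformly in $t$. By Lemma~\ref{wick}, the $\bZ^N$ are Gaussian drivers with uniform constants.

For $|t|\le N$, \eqref{decay} with $\sigma=0$ gives $\|(K\mathcal B_Nh)(t)\|_{L^2}\lesssim(N^{-1}+e^{-c(t+N)})\|h\|_\fh$. By Lemma~\ref{wick} again, $\bZ^N\to(0,D,0)$ in probability in $C_{\rm loc}(\R;\mathcal Z)$.

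\medskip\noindent\emph{Step 2: Joining two states.}
By Lemma~\ref{obs} with $\sigma=1/4$ and the implicit function theorem, there is $\delta_0>0$ with the following property. If a triple is $\delta_0$-close to $(0,D,0)$ in $C(I_0;\mathcal Z)$, then any two states of $\cH'$-norm at most $\delta_0$ are joined on $I_0$ by a solution of \eqref{forced} with force in $\chi L^2H^{-1/4}$.

Let $T\ge N$. Let $y^+$ solve $\cL y^++\cN(y^+;\bZ^N)=0$ forwards from a datum in $B_\cH(R)$ at time $-T$. Let $y^-$ solve $\cL y^-+\cN(y^-;\bZ^N)=2a\partial_ty^-$ backwards from a datum in $B_\cH(R+1)$ at time $T$. The second equation is the damped equation for the time-reversed driver.

Proposition~\ref{propD} gives $R'=R'(R,\eps)$ such that, for any $T_1\le N-T_0$, with probability at least $1-\eps/3$ all these solutions satisfy $y^+[-T_1],\,y^-[T_0+T_1]\in B_\cH(R')$. We now choose the parameters in turn.
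\begin{itemize}
\item By Lemma~\ref{stab}, choose $T_1$ so that the limit equation takes $B_\cH(R')$ into the ball of radius $\delta_0/2$ of $\cH'$ in time $T_1$.
\item By Step 1 and the compactness of $B_\cH(R')$ in $\cH'$, choose $N$ so that, outside a further event of probability $\eps/3$, both $y^+[0]$ and $y^-[T_0]$ have norm at most $\delta_0$, and $\bZ^N$ is $\delta_0$-close to $(0,D,0)$ on $I_0$.
\item Choose $T\in T_0\mathbb N$ so that $\|k_N[T]\|_\cH\le1$ with probability at least $1-\eps/3$.
\end{itemize}
Given $v_0,v_1\in B_\cH(R)$, take $y^+[-T]=v_0$ and $y^-[T]=v_1-k_N[T]$. Join them on $I_0$ to form a function $y$. Then $v=y+k_N$ goes from $v_0$ to $v_1$ and solves $\cL v+\cN(v;\bZ)=F+\cL k_N$, with $F\in\chi L^2H^{-1/4}+aL^2H^{-1/4}$.

By $\mathbf{(S2)}$, $F$ lies in the closure of $\chi L^2$ in $L^2H^{-1/4}$. Smoothing the Brownian motions shows that $k_N$ is a limit in $C_t\cH'$ of responses to forces in $\chi L^2$. Continuous dependence gives $\mathbf{(I)}$ on $[-T,T]$, and stationarity moves it to $[0,2T]$.
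\end{proof}

\subsubsection{Verification of the coupling condition}

\begin{proof}[Proof of $\mathbf{(C)}$]
Work on one block, say $I_0$, and write $X=X_0$, $d=d_0$ and $V=3\wick{u^2}$. If $\omega_0'=\omega_0+\zeta$, then $w=u'-u$ solves
\begin{equation}\label{diff}
\cL w+Vw+3uw^2+w^3=\chi\zeta .
\end{equation}
In $H^{-1/12}$, the three terms after $\cL w$ are bounded by constants times $X\|w\|_{H^{3/4}}$, $X\|w\|_{H^{3/4}}^2$ and $\|w\|_{H^{3/4}}^3$.

\medskip\noindent\emph{Step 1: Growth.}
Let $\Lambda_\lambda=(\lambda^2-\Delta)^{1/2}$, and use the squared norm $\|\Lambda_\lambda^{3/4}w\|_{L^2}^2+\|\Lambda_\lambda^{-1/4}\partial_tw\|_{L^2}^2$. Since $\|\Lambda_\lambda^{-1/4}\phi\|_{L^2}\le\lambda^{-1/6}\|\phi\|_{H^{-1/12}}$, solutions of $\cL w+Vw=0$ grow in this norm at rate at most $C(\lambda+\lambda^{-1/6}X)$. With $\lambda=X^{6/7}$, the linear propagators on the block have norm at most $\exp(CX^{6/7})$ in $\cH'$. By a continuity argument, a bound of the same form holds for \eqref{diff} with $\zeta=0$, provided $d\le\exp(-C'X^{6/7})$.

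\medskip\noindent\emph{Step 2: Linear feedback.}
Fix $M_1\ge1$, and consider potentials of norm at most $6M_1$ in $C(I_0;W^{-1/12,3})$. Let $\zeta$ range over the span $\R^{n_*}$ of the first $n_*$ basis vectors. Write the final state of $\cL w+Vw=\chi\zeta$ as $S_Vw[0]+A_V\zeta$. The operators $S_V-S(T_0)$ are uniformly bounded from $\cH'$ to $\cH^{11/12}$.

By Lemma~\ref{obs}, each $y$ in the unit ball of $\cH^{11/12}$ is reached from zero by a control bounded in $L^2H^{-1/12}$. For $V=0$ the response map from $L^2H^{-1/12}$ to $C_t\cH'$ is compact, and the response for general $V$ is a uniformly bounded linear function of this one. So we may project the controls. For any $\eta>0$ and $n_*$ large, every such $y$ and $V$ admit $\zeta\in\R^{n_*}$ with $|\zeta|\le C(n_*)$ and $\|A_V\zeta-y\|_{\cH'}\le\eta$.

For $\beta>0$, the minimizer of $\|A_V\zeta-y\|^2+\beta|\zeta|^2$ has residual $\beta(A_VA_V^*+\beta)^{-1}y$. Its norm is therefore at most $2\eta$ when $\beta$ is small. Put $F_V=-A_V^*(A_VA_V^*+\beta)^{-1}S_V$. For small $\eta$,
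\[\|S_V+A_VF_V\|=\|\beta(A_VA_V^*+\beta)^{-1}S_V\|\le\|S(T_0)\|+C(M_1)\eta\le\tfrac14 .\]
The map $V\mapsto F_V$ is bounded and Lipschitz.

\medskip\noindent\emph{Step 3: The rule.}
If $d>\delta$, take $\omega_0'=\omega_0$. Otherwise freeze the histories and all coordinates of $\omega_0$ except the first $n_*$, which we denote by $z$. Let $\vartheta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[\zeta(z)=\vartheta\big(X(z)/M_1\big)F_{V(z)}w[0],\qquad \Psi(z)=z+\zeta(z).\]
As $X\ge|\omega_0|_*$, the map $\zeta$ is supported in a fixed ball $B\subset\R^{n_*}$. By \eqref{diff} with zero datum, $X$ and $V$ are locally Lipschitz in $z$ on $\{X<3M_1\}$, with a constant depending only on $M_1$. Hence $\zeta$ and its Lipschitz constant are $O(d)$.

For small $\delta$, the map $\Psi$ is thus a bi-Lipschitz bijection of $B$. With $\nu$ the standard Gaussian measure, the change of variables formula gives $(1-Cd)\Psi_*(\nu|_B)\le\nu|_B$. If $z\notin B$, accept and set $z'=z$. If $z\in B$, accept with probability $1-Cd$ and set $z'=\Psi(z)$. Otherwise reject, and sample $z'$ from the normalized difference of the two measures. Then $z'$ has law $\nu$, and $|z'-z|\le\operatorname{diam}B$.

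\medskip\noindent\emph{Step 4: Iteration.}
Put $b_j=C_1X_j^{6/7}\mathbf 1_{X_j>M_1}$, with $C_1$ large and independent of $M_1$. There is $\delta_1=\delta_1(M_1)$ such that an accepted step with $d_j\le\delta_1e^{-b_j}$ gives
\[d_{j+1}\le\tfrac12e^{b_j}d_j,\qquad \sup_{I_j}\|w[t]\|_{\cH'}\le C(M_1)e^{b_j}d_j .\]
If $X_j\ge2M_1$, this is Step 1. If $X_j<2M_1$, the nonlinear terms contribute at most $C(M_1)d_j^2\le d_j/4$. The linear part is a convex combination of $S_V$ and $S_V+A_VF_V$, and it equals the latter when $X_j\le M_1$.

Since $6/7<0.9$, we can choose $M_1$ with $C_1MM_1^{6/7-0.9}\le1/10$. If $j$ is $M$-regular, then $b_j+\dots+b_{j+i-1}\le i/10$. For $\delta\le\delta_1/2$, induction gives $d_{j+i}\le2^{-i}e^{i/10}\delta\le e^{-i/2}\delta$ until the first rejection. The remaining assertions follow once $C\delta\le1/10$.
\end{proof}

\section{Proof of mixing and the LDP}\label{sec3}

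\subsection{Good times}
Let $\rho_j\ge1$ be a stationary sequence with all moments that dominates $|\omega_j|_*$ and the suprema over $I_j$ of $\rho$, $\|\bZ\|_{\mathcal Z}$ and $\|Z[t]\|_{\cH^{-\sigma_0/2}}$.

We will repeatedly use \eqref{borell} to write $\omega=\omega^\circ+g$, with $\omega^\circ$ typical and $g\in\fh$. By \eqref{cov}, $v^\circ:=u-Z(\omega^\circ)$ solves \eqref{forced} for $\bZ(\omega^\circ)$, with force $\chi g$ and datum $v_0+(Kg)[0]$. Put
\[G_j=\sum_{i\in\mathbb Z}e^{-c|j-i|}\|g\|^2_{L^2(I_i\times\T)},\qquad\text{so that}\qquad\sum_jG_j\lesssim\|g\|_\fh^2 .\]
Then $\mathbf{(D)}$ gives
\begin{equation}\label{tilt}
\sup_{I_j}\|v^\circ[t]\|_\cH\le\rho_j(\omega^\circ)+C\big(G_j+e^{-cj}(\|v_0\|_\cH+\|g\|_\fh)^8\big)^{0.53}.
\end{equation}
Since $2\cdot0.53\cdot0.9<1$, it follows that
\begin{equation}\label{Xb}
X_j^{0.9}\lesssim\rho_j(\omega^\circ)^2+G_j+e^{-cj}(\|v_0\|_\cH+\|g\|_\fh)^8 .
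\end{equation}

Fix $M_0\ge40\,\E\rho_j^2$. Call $j$ \emph{nice} if the averages of $\rho_i(\omega^\circ)^2$ and of $G_i$ over $j\le i<j+l$ are at most $M_0$, for every $l\ge1$. By the maximal ergodic inequality, the first condition fails with probability at most $1/40$ when $\omega^\circ$ has law $\PP$. By the Hardy--Littlewood inequality, the second fails for at most $C\|g\|_\fh^2/M_0$ indices.

Put $M=R=CM_0$ with $C$ large. Take $\delta$ from $\mathbf{(C)}$, and $T=\ell T_0$ from $\mathbf{(I)}$ with $\eps=1/80$. There is a finite symmetric set $\mathcal G$ of finite combinations of basis vectors such that, with probability at least $1-1/40$:
\begin{itemize}
\item[$(*)$] for all $v_0,v_1\in B_\cH(R)$ and $\|g\|_{L^2((0,T)\times\T)}^2\le\ell M_0$, there is $h\in\mathcal G$ such that the force $\chi(g+h)$ steers $v_0$ to within $\delta$ of $v_1$ in $\cH'$.
\end{itemize}
Indeed, the triples $(v_0,v_1,g)$ form a compact set for the $\cH'$ and weak $L^2$ topologies, and the final state is continuous on it. So, on the event in $\mathbf{(I)}$, finitely many elements of a fixed countable dense set suffice.

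Call $j$ \emph{good} if $j$ and $j+\ell$ are nice and $\omega^\circ$ has property $(*)$ on the blocks $j,\dots,j+\ell-1$.

The \emph{global step} on these blocks is the following Metropolis move. Pick $h\in\mathcal G$ uniformly and translate it to the blocks. Set $\omega'=\omega+h$ with probability $\min\{1,e^{-\xi(h)-\|h\|^2/2}\}$, and $\omega'=\omega$ otherwise. This preserves the law of white noise.

\begin{lemma}\label{good}
There is $p=p(M_0)>0$ with the following property. Let $u,u'$ have data $v_0,v_0'$ and the same past $\omega_-$. Let $\omega=\omega^\circ+g$, and assume $e^{-cj}(\|v_0\|_\cH+\|v_0'\|_\cH+\|g\|_\fh)^8\le1$.
\begin{enumerate}
\item If $j$ is nice, then it is $M$-regular.
\item If $j$ is good and $\sum_{i<j}e^{-c(j-i)}\|\omega_i'-\omega_i\|_{L^2}^2\le1$, then the global step gives $d_{j+\ell}\le\delta$ with probability at least $p$, conditionally on $\omega$ and the histories.
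\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is \eqref{Xb}. For the second, $u'-Z(\omega^\circ)$ solves \eqref{forced} with force $\chi(g+\omega'-\omega)$. By $\mathbf{(D)}$ it lies in $B_\cH(R)$ at time $jT_0$. By \eqref{tilt}, so does $v^\circ$ at time $(j+\ell)T_0$. Thus $(*)$ provides an $h\in\mathcal G$ giving $d_{j+\ell}\le\delta$. It is picked with probability $1/|\mathcal G|$. Its acceptance probability is bounded below, since the regularity of $j$ bounds $|\omega_i|_*$ on these blocks, and hence $\xi(h)$.
\end{proof}

\subsection{Proof of statement (b): exponential mixing}\leavevmode

\medskip\noindent\emph{Step 1: Coupling.}
Let $v_0,v_0'$ be $\mathcal F_0$-measurable data of norm at most $e^{c_1n}$, with $c_1$ small and $n$ large. Both kinds of step displace the noise by a bounded amount per block. So there is $\ell'$ such that the sum in Lemma~\ref{good}(2) is at most $1$ whenever $\omega'=\omega$ on the $\ell'$ blocks before $j$.

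Divide time into \emph{cycles} of $\ell'+\ell$ blocks. If $d\le\delta$ at the start of a cycle, use the local step throughout it. Otherwise use $\omega'=\omega$ for $\ell'$ blocks, and then the global step. The resulting $\omega'$ is a white noise independent of $\mathcal F_0$.

Call a cycle starting at $j$ \emph{good} if $j$ is nice and $j+\ell'$ is good. The conditions on $\omega^\circ$ fail with probability at most $1/10$. By Markov's inequality, with probability at least $1/2$ they hold for at least $4/5$ of the cycles in $[n/4,n/2]$. Apply \eqref{borell} to this event with $\|g\|_\fh^2\le\eta n$, where $\eta$ is so small that $g$ spoils at most $1/5$ of these cycles. Outside a set of probability $e^{-\eta n/2}$, there are then at least $c_2n$ good cycles in $[n/4,n/2]$, and Lemma~\ref{good} applies to them.

Condition on such an $\omega$ and on $\mathcal F_0$. A \emph{trial} starts at the next good cycle. With probability at least $p$, we have $d\le\delta$ at the start or at the end of that cycle, and both times are $M$-regular. If this does not occur, the trial fails. If it does, the trial fails at the next rejection, and succeeds if there is none.

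Let $\tau$ be the number of good cycles used by a trial. By $\mathbf{(C)}$, given all earlier trials, the failure probability is at most $1-p/2$, and $\PP(\text{failure},\ \tau>i)\le Ce^{-i/2}$. So $\E(e^{\gamma_1\tau};\text{failure})\le1$ for some $\gamma_1>0$. By induction, failed trials exhaust all $c_2n$ good cycles with probability at most $e^{-\gamma_1c_2n}$. After a successful trial, the solutions are $Ce^{-n/6}$-close on $I_n$.

Let $\|f\|_L\le1$ and $t\in I_n$. Let $\varphi(\omega_-,v)$ be the expectation of $f(u[t])$ over the future noise, for the datum $v$. We have shown that, for some $\gamma>0$,
\begin{equation}\label{two}
\E|\varphi(\omega_-,v_0)-\varphi(\omega_-,v_0')|\le Ce^{-\gamma t}.
\end{equation}

\medskip\noindent\emph{Step 2: Forgetting the past noise.}
The function $\varphi$ is continuous in $v$. For $g\in\fh$ supported in the past, \eqref{cov} shows that
\begin{equation}\label{equiv}
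(\omega_-,v)\quad\text{and}\quad\big(\omega_--g,\ v+(Kg)[0]\big)\quad\text{generate the same solution for }t\ge0 .
\end{equation}
Let $\mathfrak m$ be a median of $\varphi(\cdot,0)$. Apply \eqref{borell} with radius $t$ to the sets $\{\varphi(\cdot,0)\le\mathfrak m\}$ and $\{\varphi(\cdot,0)\ge\mathfrak m\}$. Outside a set of probability $2e^{-t^2/2}$, we obtain $v^\pm\in B_\cH(Ct)$ with
\[\varphi(\omega_-,v^-)<\mathfrak m+e^{-t},\qquad \varphi(\omega_-,v^+)>\mathfrak m-e^{-t}.\]
They can be selected measurably from a countable dense set. Using them as $v_0'$ in \eqref{two}, we get for every admissible datum
\begin{equation}\label{med}
\E|\varphi(\omega_-,v_0)-\mathfrak m|\le Ce^{-\gamma t}+2\PP(\|v_0\|_\cH>e^{c_1n}).
\end{equation}

\medskip\noindent\emph{Step 3: The stationary solution.}
Let $v^{(n)}$ solve \eqref{veq} with zero datum at an independent time that is uniform in $[-n,0]$. Since $\|v^{(n)}[0]\|_\cH\le\rho(0)$, the laws of $(\omega,v^{(n)}[0])$ are tight for the $\cH'$ topology. Any limit $(\omega,v_0)$ gives an admissible datum.

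The solution at finitely many times is measurable in $\omega$, and continuous in the datum on each compact set $B_\cH(R)\subset\cH'$. The law of $\omega$ is fixed, so by Lusin's theorem the finite-dimensional distributions converge. A time shift by $t$ changes those of $Z+v^{(n)}$ by $O(t/n)$ in total variation. So the limit is stationary.

Applying \eqref{med} to this solution gives $|\mathfrak m-\langle f,\mu_*\rangle|\le Ce^{-\gamma t}$, after decreasing $\gamma$. Then \eqref{med} becomes \eqref{mix}, which also gives uniqueness. \qed

\subsection{Proof of statement (c): the LDP}
Write $\hat L_n=L_{nT_0}$. It suffices to treat these times, as $L_t$ is within $O(1/n)$ of $\hat L_n$ for $t\in I_n$. The first lemma compares two data on exponentially rare events.

\begin{lemma}\label{compare}
For $\eps\in(0,1/4)$ and $Q\ge1$ there is $p_1>0$ such that the following holds for large $n$. If $v_0,v_0'\in B_\cH(n^3)$ are $\mathcal F_0$-measurable, $F\in\mathcal F_0$ and $\sigma\in\mathcal P(\cX)$, then
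\[\PP\big(F,\ \hat L_n'\in B(\sigma,6\eps)\big)\ge p_1\Big(\PP\big(F,\ \hat L_n\in B(\sigma,\eps)\big)-e^{-Qn}\Big).\]
\end{lemma}

\begin{proof}
Take $M_0$ large compared with $Q/\eps$, and apply \eqref{borell} with $\|g\|_\fh^2\le2Qn$. As above, outside a set of probability $e^{-Qn}$, at least half of the indices in $[\eps n,2\eps n]$ are good. Pick $j$ uniformly in this range. Use the same noise before block $j$, then the global step, and then the local step forever. Given such an $\omega$, with probability at least $p/4$ we have $d_{j+\ell}\le\delta$ at a regular time and no later rejection. In that case $\hat L_n$ and $\hat L_n'$ are within $4\eps+O(1/n)$ of each other.
\end{proof}

The \emph{state} at time $t$ is the pair formed by the shifted past noise and $v[t]$. The states at the times $inT_0$, $i\ge0$, form a Markov chain. Let $F_n$ be sets of pasts with $\PP(F_n)\to0$. Call a state \emph{standard} if it is equivalent, in the sense of \eqref{equiv}, to a pair $(\omega_-,v)$ with $\omega_-\notin F_n$ and $\|v\|_\cH<n^3$.

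\begin{lemma}\label{recur}
Given $\eps,Q>0$, let $n$ be large. For every $R_0$ and all large $k$, uniformly over data in $B_\cH(R_0)$, with probability at least $1-e^{-Qkn}$ all but $\eps k$ of the states at the times $inT_0$, $0\le i<k$, are standard.
\end{lemma}

\begin{proof}
By Markov's inequality, with probability at least $1/2$ there are at most $\eps k/3$ indices $i$ for which the shifted past of $\omega^\circ$ lies in $F_n$ or $\rho_{in}(\omega^\circ)>n$. Apply \eqref{borell} with $\|g\|_\fh^2\le2Qkn$. At most $CQk/n\le\eps k/3$ indices have $G_{in}>n^2$. The term $e^{-cin}(R_0+\|g\|_\fh)^8$ exceeds $1$ for only $O(\log k)$ indices. At all other indices, \eqref{tilt} gives $\|v^\circ[inT_0]\|_\cH<n^3$.
\end{proof}

\begin{lemma}\label{glue}
Let $\eps\in(0,1/4)$. Suppose that for infinitely many $n$ and for $i=1,2$, some admissible datum in $B_\cH(n)$ satisfies $\PP(\hat L_n\in B(\sigma_i,\eps))\ge e^{-\beta_in}$. Then, for every $R_0$,
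\[\liminf_{N\to\infty}\ \inf_{\|v_0\|_\cH\le R_0}\frac1N\log\PP\Big(\hat L_N\in B\big(\tfrac{\sigma_1+\sigma_2}2,9\eps\big)\Big)\ge-\frac{\beta_1+\beta_2}2 .\]
\end{lemma}

\begin{proof}
Put $Q=\max\beta_i+1$, and let $n$ run through the given values. Given the state $(\omega_-,v)$, let $q_i(\omega_-,v)$ be the probability that $\hat L_n\in B(\sigma_i,\eps)$. Let $q_i'$ be the same probability for the closed ball of radius $6\eps$. In $v$, the first is lower semicontinuous and the second is upper semicontinuous. So the selections below can be made from a countable dense set.

The set of pasts for which $q_i(\omega_-,v)>e^{-\beta_in}/2$ for some $v\in B_\cH(n)$ has probability at least $e^{-\beta_in}/2$. Apply \eqref{borell} with radius $n$, together with \eqref{equiv}. On a set $F_i^+$ of probability $1-o(1)$, the same inequality then holds for some $v\in B_\cH(Cn)$.

Put $\pi_i=p_1e^{-\beta_in}/8$. Let $F_i^-$ be the set of pasts for which $q_i'(\omega_-,v')<\pi_i$ for some $\|v'\|_\cH<n^3$. Lemma~\ref{compare}, applied to $v$, $v'$ and $F=F_i^+\cap F_i^-$, gives
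\[\tfrac18e^{-\beta_in}\PP(F)\ge\tfrac12e^{-\beta_in}\PP(F)-e^{-Qn}.\]
So $\PP(F)\le3e^{-n}$, and $F_n:=F_1^-\cup F_2^-$ has probability $o(1)$. With this choice, every standard state is \emph{favourable}, meaning that $q_i'\ge\pi_i$ for $i=1,2$.

Fix a large $n$. Divide $[0,knT_0]$, with $k$ even, into $k$ equal intervals, and assign $\sigma_1$ and $\sigma_2$ to them alternately. Consider the event that every interval starting from a favourable state has empirical distribution within $6\eps$ of its assigned measure. By the Markov property its probability is at least $(\pi_1\pi_2)^{k/2}$, which exceeds $2e^{-Qkn}$.

Intersect it with the event of Lemma~\ref{recur}. With probability at least $\frac12(\pi_1\pi_2)^{k/2}$, the measure $\hat L_{kn}$ is then within $8\eps$ of $(\sigma_1+\sigma_2)/2$. Let $k\to\infty$, and then $n\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{abstract}]
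\emph{The weak LDP.} Fix $R_0$ and define
\[\underline\cI(\sigma)=-\lim_{\eps\to0}\limsup_{n\to\infty}\sup_{v_0}\frac{\log\PP(\hat L_n\in B(\sigma,\eps))}{nT_0},\]
with the supremum over admissible data in $B_\cH(R_0)$. Define $\overline\cI$ in the same way with $\liminf$ and $\inf$. Lemma~\ref{glue} with $\sigma_1=\sigma_2$ shows that $\underline\cI=\overline\cI=:\cI$, and that $\cI$ is independent of $R_0$. The general case shows that $\cI$ is midpoint convex. It is lower semicontinuous by construction, hence convex.

Equality of these local upper and lower rates implies the lower bound for open sets and the upper bound for compact sets \cite[Theorem 4.1.11]{DZ}. This applies to any $n$-dependent choice of data in $B_\cH(R_0)$, which gives the uniformity.

\emph{Exponential tightness.} With probability at least $1/2$ we have $\sum_{0\le j<n}\rho_j\le Cn$. By \eqref{borell} and \eqref{tilt}, for large $n$, with probability at least $1-e^{-Qn}$,
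\[\int\|\mathbf u\|^{1/4}_{\cH^{-\sigma_0/2}}\,\hat L_n(d\mathbf u)\le C(1+Q)+\frac Cn\big(R_0+\sqrt{2Qn}\big)^{1.06}\le C'(1+Q).\]
This condition defines a compact subset of $\mathcal P(\cX)$. So the full LDP holds and $\cI$ is good. Varadhan's lemma gives the existence of $\Lambda$, and convex duality gives $\cI=\Lambda^*$ \cite[Theorem 4.5.10]{DZ}.

\emph{The zero of $\cI$.} Let $\|f\|_L\le1$ and $\eps>0$. Let $F_n$ be the set of pasts for which, for some $\|v\|_\cH<n^3$, the conditional mean of $\langle f,\hat L_n\rangle$ exceeds $\langle f,\mu_*\rangle+\eps$. Selecting such a $v$ measurably and applying \eqref{mix} gives $\PP(F_n)\to0$. For fixed large $n$, Lemma~\ref{recur} and the Azuma--Hoeffding inequality give
\[\PP\big(\langle f,\hat L_{kn}\rangle>\langle f,\mu_*\rangle+4\eps\big)\le e^{-kn}+e^{-\eps^2k/8}.\]
By the LDP lower bound, $\cI(\sigma)>0$ for all $\sigma\ne\mu_*$. The good rate function $\cI$ attains its infimum $0$, so $\cI(\mu_*)=0$.
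\end{proof}

\appendix

\section{Auxiliary results}

\subsection{Two Gaussian inequalities}
Let $\Phi$ be the standard normal distribution function and $B_\fh$ the unit ball of $\fh$. Borell's inequality \cite{Bor} states that for any event $A$ and $r>0$, in inner measure,
\begin{equation}\label{borell}
\PP(A+rB_\fh)\ge\Phi\big(\Phi^{-1}(\PP(A))+r\big).
\end{equation}
If $\PP(A)\ge1/2$, the right-hand side is at least $1-e^{-r^2/2}$. In general, $\Phi^{-1}(e^{-q})\ge-\sqrt{2q}$.

For an event $\mathcal C$ of positive probability and $\|\phi\|_\fh=1$, Jensen's inequality gives $\lambda\E(\xi(\phi)|\mathcal C)\le\lambda^2/2+\log(1/\PP(\mathcal C))$ for every $\lambda$. Hence there is $h\in\fh$ with
\begin{equation}\label{bary}
\E(\xi(\phi)\,|\,\mathcal C)=\langle h,\phi\rangle\ \text{ for all }\phi\in\fh,\qquad \|h\|_\fh^2\le2\log(1/\PP(\mathcal C)).
\end{equation}

\subsection{Wick powers}
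The following is the construction of \cite{GKO}, in a form that needs no translation invariance.

\begin{lemma}\label{wick}
Let $K'$ satisfy \eqref{CM}, let $j\le3$ and $\eps>0$, and let $J$ be a unit interval. Then $\wick{(K'\xi)^j}\in C(J;W^{-\eps,\infty})$ and $(K'\xi)[\cdot]\in C(J;\cH^{-\eps})$, with all moments bounded in terms of $A_0$. If $K''$ also satisfies \eqref{CM} and $\sup_{t\in J}\|K'(t)-K''(t)\|_{\fh\to L^2}\le d\le1$, then the differences of the Wick powers are $O(d^\gamma)$ in $L^q(\PP;C(J;W^{-\eps,\infty}))$, for some $\gamma=\gamma(\eps)>0$ and all $q$.
\end{lemma}

\begin{proof}
Define $\langle\wick{(K'\xi)^j}(t),\phi\rangle$ as the multiple Wiener integral whose kernel is $(K'(t)^*)^{\otimes j}$ applied to the measure $\phi\,dx$ on the diagonal. For small $\gamma>0$,
\[\sum_{n_1+\dots+n_j=n}\ \prod_i\langle n_i\rangle^{-2+2\gamma}\lesssim\langle n\rangle^{-2+6\gamma}.\]
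So the $L^2(\PP)$ norm of this integral is at most $C\|K'(t)\|^j_{\fh\to H^{1-\gamma}}\|\phi\|_{H^{-1+3\gamma}}$, and the bound is multilinear in $K'(t)$.

By interpolation, $K'(t)-K'(t')$ is $O(|t-t'|^\gamma)$ and $K'(t)-K''(t)$ is $O(d^\gamma)$, as maps into $H^{1-\gamma}$. Take $\phi=\langle\nabla\rangle^{-\eps/2}\delta_x$ with $6\gamma<\eps$. Hypercontractivity, Sobolev embedding and Kolmogorov's criterion give the claims, after decreasing $\gamma$. The velocity is treated in the same way, since $\partial_tK'$ is $\frac12$-H\"older into $H^{-1}$ by \eqref{CM}.
\end{proof}

In particular, the Hermite polynomials of a regularized field, taken with its own variance, converge to these Wick powers. This holds both for mollification of the field and for a cutoff on the modes of $\xi$.

\subsection{Energy decay for the classical equation}
This is the multiplier method of \cite{Zua}.

\begin{lemma}\label{mult}
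If $m$ is smooth in $x$ and $\cL m+m^3=g$ on $[t_0,t]$, then
\[\cE(m(t))\le Ce^{-c(t-t_0)}\cE(m(t_0))+C\|g\|^2_{L^2((t_0,t)\times\T)}+C .\]
\end{lemma}

\begin{proof}
Choose a smooth periodic vector field $q$ with $Dq=\mathrm{Id}$ outside a neighbourhood of $\Gamma$ on which $a\ge a_0>0$. Put $\alpha=\frac12\operatorname{div}q-\frac14+\lambda a$ and $G=\int\partial_tm\,(q\cdot\nabla m+\alpha m)$. Integration by parts gives
\begin{align*}
G'={}&\int(\lambda a-\tfrac14)|\partial_tm|^2-\int(Dq-\tfrac14+\lambda a)\nabla m\cdot\nabla m-\int(\tfrac14\operatorname{div}q-\tfrac14+\lambda a)m^4\\
&+\int(g-a\partial_tm)(q\cdot\nabla m+\alpha m)+O(\|m\|_{L^2}^2).
\end{align*}
Take $\lambda$ large, and use $\|m\|_{L^2}^2\lesssim\cE^{1/2}$. Then $G'\le-c\cE+C(\int a|\partial_tm|^2+\|g\|_{L^2}^2+1)$. Also $\cE'=-\int a|\partial_tm|^2+\int g\,\partial_tm$. For small $\eta$, the quantity $\cE+\eta G$ is comparable to $\cE$, and its derivative is at most $-c'\cE+C(\|g\|_{L^2}^2+1)$.
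\end{proof}

\section{Proofs of the linear estimates}

\subsection{Observability with distributional potentials}
Fix $\psi\in C^\infty(\T)$, equal to $1$ near $\Gamma$ and supported in $\{a>0\}$. A potential in $W^{-1/12,3}$ maps $H^{3/4}$ to $H^{-1/12}$, and by duality $H^{1/12}$ to $H^{-3/4}$. So the equations below are well posed.

\begin{lemma}\label{obs}
Let $T_0$ be large, $\sigma\in[1/12,1/4]$ and $\sup_{[0,T_0]}\|V\|_{W^{-1/12,3}}\le X$. Every solution of $\Box\phi\pm a\partial_t\phi+\phi+V\phi=0$ in $C_t\cH^\sigma$ satisfies
\[\sup_{[0,T_0]}\|\phi[t]\|_{\cH^\sigma}\le C(X)\|\psi\phi\|_{L^2(0,T_0;H^\sigma)}.\]
Consequently, the equation $\cL w+Vw=\chi h$ can be steered in time $T_0$ from zero to any $y\in\cH^{1-\sigma}$, with $\|h\|_{L^2H^{-\sigma}}\le C(X)\|y\|_{\cH^{1-\sigma}}$. The time $T_0$ does not depend on $X$.
\end{lemma}

\begin{proof}
The second claim is dual to the first, because $\psi/\chi$ is smooth by $\mathbf{(S2)}$.

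Identify $\T\setminus\Gamma$ with $Q=(0,2\pi)^2$, and centre the time interval as $(-T,T)$. Take a ball $Q'\supset\overline Q$ and a point $x_0\notin\overline{Q'}$. Put $\varpi=\exp\big(\gamma(|x-x_0|^2-t^2/2)\big)$. For $T$ large, independently of $\gamma>0$,
\[\varpi_1:=\max_{|t|\ge T-1,\ x\in\overline Q}\varpi\ <\ \varpi_2:=\min_{|t|\le1,\ x\in\overline Q}\varpi .\]
Let $\Box_\lambda=e^{\lambda\varpi}\Box e^{-\lambda\varpi}$, and let $\Lambda_\lambda=(\lambda^2-\Delta)^{1/2}$ on $\R^2$. We use the classical Carleman estimate; see for instance \cite{BBE}. For a fixed large $\gamma$ and all large $\lambda$, with space-time $L^2$ norms,
\[\lambda^{1/2}\big(\|\partial_ty\|+\|\Lambda_\lambda y\|\big)\le C\|\Box_\lambda y\|,\qquad y\in C_c^\infty((-T,T)\times Q').\]

For $y$ supported in $(-T,T)\times Q$, apply this to $\vartheta\Lambda_\lambda^{\sigma-1}y$, where $\vartheta\in C_c^\infty(Q')$ equals $1$ near $\overline Q$. The operator $\Box_\lambda-\Box$ is $\lambda$ times a first-order operator plus $\lambda^2$ times a function, with smooth coefficients. By the symbolic calculus with parameter $\lambda$,
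\[\|[\Box_\lambda,\vartheta\Lambda_\lambda^{\sigma-1}]y\|\lesssim\|\Lambda_\lambda^{\sigma-1}\partial_ty\|+\|\Lambda_\lambda^\sigma y\| .\]
Also $(1-\vartheta)\Lambda_\lambda^{\sigma-1}y=[\Lambda_\lambda^{\sigma-1},\vartheta]y$ gains a factor $\lambda^{-1}$. Absorbing these errors gives
\begin{equation}\label{carl}
\lambda^{1/2}\big(\|\Lambda_\lambda^{\sigma-1}\partial_ty\|+\|\Lambda_\lambda^\sigma y\|\big)\le C\|\Lambda_\lambda^{\sigma-1}\Box_\lambda y\| .
\end{equation}
By mollification, this holds whenever all the norms are finite.

Choose $\vartheta_1\in C_c^\infty(-T,T)$ equal to $1$ for $|t|\le T-1$. Choose $\vartheta_2\in C_c^\infty(Q)$ such that $\psi=1$ on the support of $1-\vartheta_2$. Apply \eqref{carl} to $y=e^{\lambda\varpi}\vartheta_1\vartheta_2\phi$. We have $\|\Lambda_\lambda^{\sigma-1}(Vy)\|\le\|Vy\|_{L^2H^{-3/4}}\lesssim X\|\Lambda_\lambda^\sigma y\|$. So the potential, mass and damping terms are absorbed for $\lambda\ge\lambda(X)$, and only the commutators with the cutoffs remain. Removing the weights, we get
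\[\|\phi\|_{L^2(-1,1;H^\sigma)}\le C\lambda^Ce^{-\lambda(\varpi_2-\varpi_1)}\sup_t\|\phi[t]\|_{\cH^\sigma}+C_\lambda\|\psi\phi\|_{L^2H^\sigma}.\]

The equation gives $\|\partial_t^2\phi\|_{H^{\sigma-2}}\le C(X)\|\phi[t]\|_{\cH^\sigma}$, and the norms $\|\phi[t]\|_{\cH^\sigma}$ at different times are comparable. Interpolating $\partial_t\phi$ between $\phi$ and $\partial_t^2\phi$ therefore gives $\sup_t\|\phi[t]\|_{\cH^\sigma}\le C(X)\|\phi\|_{L^2(-1,1;H^\sigma)}$. Taking $\lambda$ large completes the proof.
\end{proof}

\subsection{Asymptotics of the counterterm}
Let $e_n=e^{in\cdot x}/2\pi$, and let $g_n(\tau)$ be the first component of $S(\tau)(0,\chi e_n)$. Put
\[\sigma_N(\tau,x)=\sum_{|n|\le N}\int_\tau^\infty|g_n(\tau',x)|^2d\tau' .\]
Thus $\sigma_N(0,x)$ is the variance of $Z(t,x)$ when only the modes $|n|\le N$ of $\xi$ are kept.

\begin{lemma}\label{variance}
In $C^1(\T)$, uniformly in $\tau\ge0$,
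\[\sigma_N(\tau,\cdot)=\theta(\tau,\cdot)\log N+\theta_0(\tau,\cdot)+O(N^{-1}e^{-c\tau}),\qquad \theta,\theta_0=O(e^{-c\tau}).\]
Moreover
\[\theta(0,x)=\frac1{8\pi^2}\int_{S^1}\int_0^\infty\chi(x+\tau\nu)^2\exp\Big(-\int_0^\tau a(x+\tau'\nu)\,d\tau'\Big)d\tau\,d\nu>0 .\]
\end{lemma}

\begin{proof}
For $n\ne0$ put $\nu=n/|n|$ and
\[b_\pm(\tau,x,\nu)=\pm\frac1{2i}\chi(x\pm\tau\nu)\exp\Big(-\frac12\int_0^\tau a(x\pm\tau'\nu)\,d\tau'\Big).\]
By $\mathbf{(S1)}$, these functions and their derivatives decay exponentially in $\tau$. They solve $\partial_\tau b_\pm=\pm\nu\cdot\nabla b_\pm-ab_\pm/2$. Write
\[g_n=e_n\Big(|n|^{-1}\sum_\pm e^{\pm i|n|\tau}b_\pm+r_n\Big).\]
Then $\cL(e_nr_n)=e_nF_n$, with $F_n=O(|n|^{-1}e^{-c\tau})$ in each $C^k$. Also $r_n(0)=0$, and $\partial_\tau r_n(0)=O(|n|^{-1})$ in each $C^k$.

Apply \eqref{decay} to $e_n\partial_x^\alpha r_n$, by induction on $|\alpha|\le4$. The commutators with $a$ involve only $e_n\partial_\tau\partial_x^\beta r_n$ with $|\beta|<|\alpha|$. We get $\|(e_n\partial_x^\alpha r_n)[\tau]\|_{\cH^1}\lesssim|n|^{-1}e^{-c\tau}$. Since $|n|\|e_nr\|_{L^2}\le\|\nabla(e_nr)\|_{L^2}+\|e_n\nabla r\|_{L^2}$, it follows that $r_n=O(|n|^{-2}e^{-c\tau})$ in $H^3\subset C^1$.

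The oscillating cross term in $|g_n|^2$ gains a factor $|n|^{-1}$ after integration by parts in $\tau$. Therefore, in $C^1$,
\[\int_\tau^\infty|g_n|^2=\frac1{4\pi^2|n|^2}\int_\tau^\infty\big(|b_+|^2+|b_-|^2\big)+O(|n|^{-3}e^{-c\tau}).\]
The leading coefficient is smooth in $\nu$, so comparing the lattice sum with an integral gives the expansion. Finally $\theta(0,x)>0$, because every ray meets $\Gamma$, where $\chi\ne0$.
\end{proof}

\end{document}
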